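\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{coro}[theor]{Corollary}

\newenvironment{pf}{{\it Proof.}}{\hfill $\square$\\}

\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf Left-orderable fundamental groups and the spectrum of coclosed $1$-forms
\footnotetext{$2020$ \textit{Mathematics Subject Classification.} Primary 57M60, 58J50; Secondary 57R30, 57K32, 20F60.}
}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold with volume entropy $h$, and let
$\lambda_1^*$ be the least eigenvalue of the Laplacian on its coclosed
$1$-forms. We prove that $\lambda_1^*\leq h^2$ whenever $\pi_1(M)$ acts
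non-trivially on the line, and that equality can occur. For hyperbolic
$3$-manifolds the bound improves to $\lambda_1^*<17/5$. Together with work of
Lin and Lipnowski, this proves the L-space conjecture for every closed oriented
hyperbolic $3$-manifold with $\lambda_1^*\geq 17/5$, and for every closed
oriented $3$-manifold with $\mathrm{Ric}\geq -2$ and $\lambda_1^*>4$.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold, $\Mt$ its universal
cover, and $\Gamma=\pi_1(M)$. Two numbers attached to the metric are compared
in this article. The first is the {\em volume entropy}
$$h=\lim_{R\rightarrow\infty}\frac1R\log \operatorname{vol}B(o,R),$$
where $B(o,R)$ is a ball in $\Mt$. The second is
$$\lambda_1^*=\inf\left\{\frac{\|da\|^2}{\|a\|^2}:\ a\neq 0
\text{ a $1$-form on $M$ with } d^*a=0\right\},$$
the norms being those of $L^2(M)$. It vanishes exactly when $b_1(M)>0$, and
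otherwise it is the first eigenvalue of the Hodge Laplacian on coexact
$1$-forms.

Actions on the line are always by orientation preserving homeomorphisms, and
an action is {\em non-trivial} if some element moves some point. A countable
group has such an action if and only if it has a non-trivial left-orderable
quotient. As usual in $3$-manifold topology, the trivial group is not counted
as left-orderable.

The {\em L-space conjecture} \cite{bgw,juhasz} asserts that three conditions on
an irreducible rational homology $3$-sphere are equivalent: its fundamental
group is left-orderable; it carries a co-orientable taut foliation; it is not
an L-space. The following results form the background to ours.

\begin{enumerate}
\item An L-space has no co-orientable taut foliation
\cite{os,kmos,bowden,kr}. This is the one implication known in general. The
whole conjecture holds for graph manifolds \cite{bc,hrrw}, and in Heegaard
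genus two a left order produces a taut foliation \cite{li}.
\item Many hyperbolic $3$-manifolds are known to have non-orderable groups
\cite{cd,rss,dunfield}; see \cite{cls} for recent work on Dehn fillings. The
proofs work with a presentation, or with the structure of a particular family
of manifolds, and rule out the possible signs of finitely many elements.
\item There is a geometric criterion for being an L-space, due to Lin
\cite{lin} and to Lin and Lipnowski \cite{ll}. If a closed oriented
$3$-manifold satisfies $\mathrm{Ric}\geq -2g$ and $\lambda_1^*>2$, then the
Seiberg--Witten equations on it have no irreducible solutions, and it is an
L-space. The hypothesis is verified for a number of hyperbolic manifolds in
\cite{ll}.
\end{enumerate}

By item 3, the conjecture predicts that a large spectral gap on coclosed
$1$-forms is incompatible with a left order. To our knowledge no statement of
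this kind was known, with any constant. The difficulty is that an order gives
only a continuous action on the line, from which there is no evident way to
obtain a differential form on $M$. Our main result is that the predicted
obstruction exists, in every dimension, and has a sharp form.

\begin{theor}\label{main}
Let $M$ be a closed connected Riemannian manifold whose fundamental group acts
non-trivially on the line. Then
$$\lambda_1^*\leq h^2.$$
Equality holds for the Brieskorn sphere $\Sigma(2,3,7)$, with its metric as the
unit tangent bundle of the hyperbolic $(2,3,7)$-orbifold.
\end{theor}

A hyperbolic $3$-manifold has $h=2$. In this case the bound can be lowered.

\begin{theor}\label{hyperbolic}
If the fundamental group of a closed hyperbolic $3$-manifold acts non-trivially
on the line, then $\lambda_1^*<17/5$.
\end{theor}

\begin{coro}\label{lspace}
Let $M$ be a closed oriented Riemannian $3$-manifold. Suppose either that
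$\mathrm{Ric}\geq -2g$ and $\lambda_1^*>4$, or that $M$ is hyperbolic and
$\lambda_1^*\geq 17/5$. Then $M$ is an L-space, it has no co-orientable taut
foliation, and $\pi_1(M)$ has no non-trivial left-orderable quotient. In
particular, the L-space conjecture holds for $M$.
\end{coro}

The first two conclusions come from items 1 and 3, and the third is new. The
scope of the corollary should be stated clearly. It proves the conjecture on a
class defined by a spectral condition, not in general. It also falls short of
the constant $2$ that the conjecture predicts: hyperbolic manifolds with
$2<\lambda_1^*<17/5$ are not covered. We do not know whether infinitely many
hyperbolic manifolds satisfy its hypothesis. As an illustration, the
computations of \cite{ll} put $\lambda_1^*$ near $9$ for the Weeks manifold,
whose group was shown to be non-orderable in \cite{cd} by an analysis of cases.
No numerical input is used in our proofs.

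Both theorems come from the construction of an integrable form, that is, of a
singular foliation of $M$, with a pointwise bound on its differential.

\begin{theor}\label{form}
Suppose that $\pi_1(M)$ acts non-trivially on the line, and let $s>h$. Then
there are a non-zero $1$-form $a$ of class $W^{1,2}$ and a measurable $1$-form
$\beta$ on $M$ such that, almost everywhere,
$$d^*a=0,\qquad da=\beta\wedge a,\qquad |\beta|\leq s.$$
\end{theor}

Integrability gives more in dimension $3$, where the operator $*d$ acts on
coclosed $1$-forms and has eigenvalues of both signs.

\begin{coro}\label{curl}
Let $M$ be an oriented Riemannian rational homology $3$-sphere whose
fundamental group acts non-trivially on the line. If $\mu_+$ and $-\mu_-$ are
the positive and negative eigenvalues of $*d$ nearest to zero, then
$\mu_+\mu_-\leq h^2$.
\end{coro}

There are also consequences for foliations in dimensions where no gauge theory
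is available. Recall that a codimension one foliation is
$\mathbb{R}$-{\em covered} if its lift to $\Mt$ has leaf space $\mathbb{R}$.

\begin{coro}\label{foliations}
Suppose that $\lambda_1^*>h^2$. Then $M$ has no co-orientable
$\mathbb{R}$-covered foliation, and every continuous oriented foliated interval
bundle over $M$ is a product.
\end{coro}

The method comes from Fenley, Feres and Parwani \cite{ffp}. They take a
continuous foliated interval bundle with a leafwise harmonic function that
increases along the fibers, and use this function as the fiber coordinate. The
Harnack inequality then makes the foliation Lipschitz, so that calculus can be
done on it. They conclude, over negatively curved manifolds, that such harmonic
functions exist only for trivial reasons. We keep their straightening but apply
it to a function that always exists and has a Harnack constant as close to $h$
as we wish. This function is an exponentially weighted sum over the group, a
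device used by Deroin, Kleptsyn and Navas to obtain Lipschitz conjugates of
actions (\cite{dkn}; see \cite[Example 1]{navas}). The use of a Harnack
constant to bound a differential form also appears in Thurston's proof of the
Milnor--Wood inequality by harmonic measures, for which see \cite{amn}. What we
add is the choice of a section of the straightened bundle by an elliptic
equation.

\vskip .15in
Here is an outline of the argument.
\begin{itemize}
\item The action is suspended to a foliated interval bundle over $M$. In
section \ref{bundles} we define a function $F$ on this bundle that increases
along the fibers, and whose increments satisfy a Harnack inequality with
constant $s$.
\item In section \ref{lipschitz}, $F$ is taken as the fiber coordinate. The
bundle becomes $M\times[0,1]$, and the leaves become the solutions of an
equation $du=\alpha(p,u)$ with $\alpha$ bounded.
\item Every section of the bundle pulls the foliation back to an integrable
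form on $M$. Since $\alpha$ is bounded, Schauder's theorem provides a section
for which this form is coclosed (section \ref{sections}). The form is not zero,
because no interior leaf is a section.
\item The Harnack inequality bounds the differential of the form. This gives
the inequality of theorem \ref{main} in section \ref{end}.
\item In constant curvature the weights also have an explicit Hessian. A second
integration by parts then gives theorem \ref{hyperbolic} (section \ref{hyp}).
The case of equality in theorem \ref{main} is treated in section
\ref{example}.
\end{itemize}

Two questions remain. One is whether $17/5$ can be replaced by $2$. The other
is whether a $3$-manifold with $\lambda_1^*>h^2$ must be an L-space, as theorem
\ref{main} and the conjecture together suggest.

\section{Foliated interval bundles}\label{bundles}

Suppose from now on that $\Gamma$ acts non-trivially on the line. Each
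component of the complement of the global fixed set is invariant. Choose one
and identify it with $(0,1)$. Then $\Gamma$ acts on $I=[0,1]$, and its only
global fixed points are $0$ and $1$. The quotient $(\Mt\times I)/\Gamma$ by the
diagonal action is a foliated interval bundle over $M$, whose leaves are
covered by the sets $\Mt\times\{t\}$. Fix a point $o\in\Mt$.

For a function $k$ on $\Mt$ and $\gamma\in\Gamma$, put
$k_\gamma(p)=k(\gamma^{-1}p)$. We call $k$ an {\em $s$-kernel} if it is smooth
and positive, $|d\log k|\leq s$, and $\sum_\gamma k_\gamma(o)<\infty$. An
$s$-kernel satisfies the Harnack inequality
\begin{equation}\label{harnack}
e^{-s\,d(p,q)}k_\gamma(q)\leq k_\gamma(p)\leq e^{s\,d(p,q)}k_\gamma(q),
\qquad p,q\in\Mt,\ \gamma\in\Gamma.
\end{equation}

\begin{lem}\label{kernel}
For every $s>h$ there is an $s$-kernel.
\end{lem}
\begin{pf}
Take $h<s'<s$. The $1$-Lipschitz function $d(o,\cdot)$ can be smoothed to a
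function $r$ with $|r-d(o,\cdot)|\leq1$ and $|dr|\leq s/s'$; see \cite{gw}. Let
$k=e^{-s'r}$. The number of points of $\Gamma o$ in $B(o,R)$ is at most a
constant times $\operatorname{vol}B(o,R+1)$. Since $s'>h$, the series
$\sum_\gamma k_\gamma(o)$ converges.
\end{pf}

Fix an $s$-kernel $k$ and define, for $p\in\Mt$ and $t\in I$,
\begin{equation}\label{F}
F(p,t)=\sum_{\gamma\in\Gamma}k_\gamma(p)\,\gamma^{-1}(t),
\qquad Z(p)=F(p,1)=\sum_{\gamma\in\Gamma}k_\gamma(p).
\end{equation}
We write $d_pF$ for the differential of $F$ in the first variable.

\begin{lem}\label{function}
Both $F$ and $d_pF$ are continuous on $\Mt\times I$, and $|d_pF|\leq sF$. For
each $p$, the map $F(p,\cdot)$ is an increasing homeomorphism of $I$ onto
$[0,Z(p)]$. Moreover $F(\delta p,\delta t)=F(p,t)$ for all $\delta\in\Gamma$.
In particular, $Z$ descends to a positive $C^1$ function on $M$.
\end{lem}
\begin{pf}
By (\ref{harnack}) and the bound $|dk_\gamma|\leq sk_\gamma$, the series for
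$F$ and its termwise differential in $p$ converge uniformly on compact sets.
This gives the first sentence. Each term is strictly increasing in $t$ and
vanishes at $t=0$, which gives the second. For the third, use
$k_\gamma(\delta p)=k_{\delta^{-1}\gamma}(p)$ and substitute $\delta\gamma$ for
$\gamma$ in the sum.
\end{pf}

\section{The Lipschitz property}\label{lipschitz}

By lemma \ref{function}, the map $(p,t)\mapsto(p,F(p,t)/Z(p))$ is a
homeomorphism of $\Mt\times I$. It identifies the bundle with $M\times I$; this
is the straightening. Write its inverse as $(p,u)\mapsto(p,t(p,u))$, so that
$$F(p,t(p,u))=uZ(p),\qquad t(\delta p,u)=\delta\,t(p,u).$$
In the new coordinates the leaves are graphs of $C^1$ functions. Their slope at
$(p,u)$ is the covector
\begin{equation}\label{alpha}
\alpha(p,u)=\frac{(d_pF)(p,t(p,u))-u\,dZ(p)}{Z(p)}.
\end{equation}
This expression is $\Gamma$-invariant, so we may take $p\in M$. It is
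continuous, satisfies $|\alpha|\leq 2s$, and vanishes for $u=0$ and $u=1$. We
extend it by zero to all $u\in\mathbb{R}$.

The original coordinate $t$ has no regularity. To differentiate across the
leaves we label them by $\tau=F(o,t)\in[0,Z(o)]$ instead. Define increasing
functions $g_\gamma$ by
$$g_\gamma(F(o,t))=\gamma^{-1}(t).$$

\begin{lem}\label{regular}
\begin{enumerate}
\item Each $g_\gamma$ is Lipschitz. Its derivative has a Borel representative
$g_\gamma'\geq0$, and these can be chosen so that for all $p$ and all $\tau$
\begin{equation}\label{density}
e^{-s\,d(o,p)}\leq\sum_{\gamma}k_\gamma(p)\,g_\gamma'(\tau)\leq e^{s\,d(o,p)}.
\end{equation}
\item The function $(p,u)\mapsto F(o,t(p,u))$ is locally Lipschitz on
$\Mt\times I$.
\end{enumerate}
\end{lem}
\begin{pf}
By definition, $\sum_\gamma k_\gamma(o)g_\gamma(\tau)=\tau$. All the terms are
increasing, so $g_\gamma$ is Lipschitz with constant $1/k_\gamma(o)$. By
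monotone convergence, $\sum_\gamma k_\gamma(o)g'_\gamma$ has integral $\tau$
over $[0,\tau]$ for every $\tau$, and hence equals $1$ almost everywhere. On a
Borel null set containing all exceptional points, redefine every $g'_\gamma$ to
be $1/Z(o)$. The sum is then $1$ everywhere, and (\ref{density}) follows from
(\ref{harnack}).

Now let $G(p,\tau)=Z(p)^{-1}\sum_\gamma k_\gamma(p)g_\gamma(\tau)$, which is
$F/Z$ in the variables $(p,\tau)$. It is $2s$-Lipschitz in $p$. By
(\ref{density}), its difference quotients in $\tau$ are bounded below by a
positive constant when $p$ stays in a compact set. Therefore the solution
$\tau$ of $G(p,\tau)=u$ is a locally Lipschitz function of $(p,u)$. This
solution is $F(o,t(p,u))$.
\end{pf}

\section{Coclosed sections}\label{sections}

A section of the straightened bundle is a function $u:M\rightarrow I$. The form
$du-\alpha(\cdot,u)$ measures its failure to be a leaf. We look for a section
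such that $Z$ times this form is coclosed.

\begin{propo}\label{schauder}
There is $u\in W^{1,2}(M)$, with $0\leq u\leq1$ and mean value $1/2$, such that
the $L^2$ form
$$a=Z\,\big(du-\alpha(\cdot,u)\big)$$
satisfies $d^*a=0$ in the sense of distributions.
\end{propo}
\begin{pf}
Given $v\in L^2(M)$, the Riesz representation theorem and the Poincar\'e
inequality give a unique $u=\mathcal{T}v\in W^{1,2}(M)$ with mean value $1/2$
and
\begin{equation}\label{weak}
\int_M Z\,\langle du-\alpha(\cdot,v),d\varphi\rangle=0
\qquad\text{for all }\varphi\in W^{1,2}(M).
\end{equation}
Taking $\varphi=u$ and using $|\alpha|\leq2s$, we see that the image of
$\mathcal{T}$ is bounded in $W^{1,2}$. It is therefore relatively compact in
$L^2$. Since $\alpha$ is bounded and continuous, $v\mapsto\alpha(\cdot,v)$ is
continuous in $L^2$, and so is $\mathcal{T}$. By Schauder's theorem
$\mathcal{T}$ has a fixed point $u$. For this $u$, equation (\ref{weak}) says
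that $d^*a=0$.

It remains to check that $u$ takes values in $I$. Put $\varphi=\max(u-1,0)$ in
(\ref{weak}). As $\alpha(\cdot,u)=0$ where $u>1$, we get
$\int_M Z|d\varphi|^2=0$. So $\varphi$ is constant, and the constant is $0$
because $u$ has mean value $1/2$. The same argument with $\varphi=\max(-u,0)$
shows that $u\geq0$.
\end{pf}

Lift $u$ and $a$ to $\Mt$, keeping their names. In the original coordinate the
section is the measurable map
$$\sigma:\Mt\rightarrow I,\qquad \sigma(p)=t(p,u(p)),$$
which satisfies $\sigma(\delta p)=\delta\sigma(p)$. Put
$\sigma_\gamma=\gamma^{-1}\circ\sigma$. The next proposition writes $a$ as a
sum of multiples of exact forms, all pointing in the same direction.

\begin{propo}\label{sum}
The form $a$ is not zero. Each $\sigma_\gamma$ is in $W^{1,2}_{\rm loc}(\Mt)$,
and there are measurable functions $\theta_\gamma\geq0$ on $\Mt$ such that,
almost everywhere,
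\begin{equation}\label{theta}
k_\gamma\,d\sigma_\gamma=\theta_\gamma\,a,\qquad
\theta_\gamma(\delta p)=\theta_{\delta^{-1}\gamma}(p).
\end{equation}
The sum $\sum_\gamma\theta_\gamma$ equals $1$ where $a\neq0$, and $0$ where
$a=0$.
\end{propo}
\begin{pf}
Let $\phi(p)=F(o,\sigma(p))$. By part 2 of lemma \ref{regular}, $\phi$ is in
$W^{1,2}_{\rm loc}$. Since $\sigma_\gamma=g_\gamma\circ\phi$ and $g_\gamma$ is
Lipschitz, $\sigma_\gamma$ is in $W^{1,2}_{\rm loc}$ as well, with
$$d\sigma_\gamma=g'_\gamma(\phi)\,d\phi.$$
This chain rule is valid for any Borel representative of $g_\gamma'$, because
$d\phi=0$ almost everywhere on the preimage of a null set.

By the definition of $\sigma$ we have $Zu=\sum_\gamma k_\gamma\sigma_\gamma$.
By (\ref{harnack}), (\ref{density}) and dominated convergence, this series
converges in $W^{1,2}_{\rm loc}$. Hence
$$Z\,du+u\,dZ=\sum_\gamma\sigma_\gamma\,dk_\gamma
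+\sum_\gamma k_\gamma\,d\sigma_\gamma.$$
The first sum on the right is $(d_pF)(p,\sigma(p))$, which equals
$u\,dZ+Z\alpha(\cdot,u)$ by (\ref{alpha}). It follows that
\begin{equation}\label{aformula}
a=\sum_\gamma k_\gamma\,d\sigma_\gamma=H\,d\phi,
\qquad\text{where } H=\sum_\gamma k_\gamma\,g'_\gamma(\phi)>0.
\end{equation}
Set $\theta_\gamma=k_\gamma g_\gamma'(\phi)/H$ where $a\neq0$, and
$\theta_\gamma=0$ elsewhere. The first identity in (\ref{theta}) and the claim
about the sum follow from (\ref{aformula}). Where $a\neq0$, that identity
determines $\theta_\gamma$. The second identity is therefore a consequence of
the invariance of $a$ and the relations
$k_\gamma\circ\delta=k_{\delta^{-1}\gamma}$ and
$\sigma_\gamma\circ\delta=\sigma_{\delta^{-1}\gamma}$.

Finally, suppose that $a=0$. Then $d\phi=0$, so $\sigma$ is almost everywhere
equal to a constant $t_0$. By equivariance $\Gamma$ fixes $t_0$, so $t_0$ is
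$0$ or $1$. Then $u\equiv0$ or $u\equiv1$, which is impossible since $u$ has
mean value $1/2$.
\end{pf}

\section{End of proof of the main theorem}\label{end}

Let $b_\gamma=d\log k_\gamma$, and define
\begin{equation}\label{beta}
\beta=\sum_{\gamma\in\Gamma}\theta_\gamma\,b_\gamma.
\end{equation}
By (\ref{theta}), this form descends to $M$. At each point it is zero or a
convex combination of covectors of norm at most $s$, so $|\beta|\leq s$.

\begin{lem}\label{da}
In the sense of distributions, $da=\beta\wedge a$.
\end{lem}
\begin{pf}
For each $\gamma$ we have
$$d(k_\gamma\,d\sigma_\gamma)=dk_\gamma\wedge d\sigma_\gamma
=\theta_\gamma\,b_\gamma\wedge a.$$
Sum over $\gamma$. The series $\sum\theta_\gamma a$ and
$\sum\theta_\gamma b_\gamma\wedge a$ converge in $L^2_{\rm loc}$, by dominated
convergence.
\end{pf}

Thus $a$, $da$ and $d^*a=0$ are all in $L^2(M)$, and elliptic regularity for
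$d+d^*$ shows that $a\in W^{1,2}$. Together with lemma \ref{kernel} and
proposition \ref{sum}, this proves theorem \ref{form}. Moreover,
$$\lambda_1^*\|a\|^2\leq\|da\|^2=\|\beta\wedge a\|^2\leq s^2\|a\|^2.$$
Letting $s$ decrease to $h$ gives the inequality of theorem \ref{main}.

For corollary \ref{curl}, note that $(\mu-\mu_+)(\mu+\mu_-)\geq0$ for every
eigenvalue $\mu$ of $*d$ on coclosed forms. Expanding $a$ in eigenforms, we get
$$\|da\|^2+(\mu_--\mu_+)\int_M a\wedge da-\mu_+\mu_-\|a\|^2\geq0.$$
The integral vanishes because $da=\beta\wedge a$. So $\mu_+\mu_-\leq s^2$ for
every $s>h$.

For corollary \ref{foliations}, the inequality shows that every action of
$\Gamma$ on the line is trivial. In particular, the holonomy of an oriented
foliated interval bundle over $M$ is trivial. The action on the leaf space of
an $\mathbb{R}$-covered foliation cannot be trivial, since the translates of a
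compact subset of $\mathbb{R}$ cover $\mathbb{R}$.

\section{Hyperbolic $3$-manifolds}\label{hyp}

Now let $M$ be a closed hyperbolic $3$-manifold and $s>2$. We identify vectors
and covectors by the metric, and use the norm on $2$-forms for which
$|b\wedge a|^2=|b|^2|a|^2-\langle a,b\rangle^2$.

The function $c=\cosh d(o,\cdot)$ is smooth, and satisfies $|dc|\leq c$ and
$\Hess c=cg$. Hence $k=c^{-s}$ is an $s$-kernel, and
\begin{equation}\label{hess}
\frac{\Hess k_\gamma}{k_\gamma}=\Big(1+\frac1s\Big)\,b_\gamma\otimes b_\gamma-sg.
\end{equation}
Let $a$, $\theta_\gamma$ and $\beta$ be constructed from this kernel. The
symmetric tensor
$$T=\sum_{\gamma\in\Gamma}\theta_\gamma\,\frac{\Hess k_\gamma}{k_\gamma}$$
is bounded and descends to $M$. It plays the role of a derivative of $\beta$
along the leaves, although $\beta$ itself is only measurable.

\begin{lem}\label{second}
$\displaystyle\int_M\big(|a|^2\tr T-T(a,a)\big)=-\int_M\langle\nabla_\beta a,a\rangle$.
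\end{lem}
\begin{pf}
Let $Y$ be a smooth vector field on $M$, lifted to $\Mt$. For smooth functions
$\kappa$ and $f$, a direct computation gives
\begin{align*}
\dv\big(\langle df,Y\rangle\,d\kappa-\langle df,d\kappa\rangle\,Y\big)
={}&\langle df,Y\rangle\tr\Hess\kappa-\Hess\kappa\,(df,Y)\\
&+\langle\nabla_{d\kappa}Y,df\rangle-\langle df,d\kappa\rangle\dv Y.
\end{align*}
The second derivatives of $f$ have canceled. By approximation, the identity
holds in the sense of distributions for $f\in W^{1,2}_{\rm loc}$. Take
$\kappa=k_\gamma$ and $f=\sigma_\gamma$, and sum over $\gamma$ using
(\ref{theta}). All the series converge in $L^2_{\rm loc}$, and we obtain
$$\dv\big(\langle a,Y\rangle\beta-\langle a,\beta\rangle Y\big)
=\langle a,Y\rangle\tr T-T(a,Y)+\langle\nabla_\beta Y,a\rangle
-\langle a,\beta\rangle\dv Y.$$
This is an identity on $M$, so the right side has integral zero. That integral
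is continuous in $Y$ for the $W^{1,2}$ norm, because $a\in L^2$ and $\beta$,
$T$ are bounded. We may therefore put $Y=a$, and the last term drops out.
\end{pf}

\begin{propo}\label{estimate}
The quotient $B=\|da\|^2/\|a\|^2$ satisfies
$$\Big(\frac32+\frac1s\Big)B-2s\leq
\Big(\frac B2+2\Big)^{1/2}\Big(\frac{2s^2}{3}-\frac B6\Big)^{1/2}.$$
\end{propo}
\begin{pf}
Rescale so that $\|a\|=1$. By (\ref{hess}), convexity and lemma \ref{da},
\begin{equation}\label{lower}
|a|^2\tr T-T(a,a)
=\Big(1+\frac1s\Big)\sum_\gamma\theta_\gamma|b_\gamma\wedge a|^2-2s|a|^2
\geq\Big(1+\frac1s\Big)|da|^2-2s|a|^2.
\end{equation}

Write $\langle\nabla_Xa,Y\rangle=S(X,Y)+\frac12da(X,Y)$, with $S$ symmetric.
Then $\tr S=0$ and $|\nabla a|^2=|S|^2+\frac12|da|^2$. Since
$\mathrm{Ric}=-2g$, Bochner's formula gives $\|\nabla a\|^2=B+2$, and so
\begin{equation}\label{S}
\|S\|^2=\frac B2+2.
\end{equation}
From $da=\beta\wedge a$ we get $da(\beta,a)=|da|^2$. Hence
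\begin{equation}\label{split}
\langle\nabla_\beta a,a\rangle=\langle S,Q\rangle+\frac12|da|^2,
\end{equation}
where $Q$ is the trace-free symmetric part of $\beta\otimes a$. Its norm is
given by
\begin{equation}\label{Q}
|Q|^2=\frac12|\beta|^2|a|^2+\frac16\langle a,\beta\rangle^2
=\frac23|\beta|^2|a|^2-\frac16|da|^2
\leq\frac{2s^2}{3}|a|^2-\frac16|da|^2.
\end{equation}
Lemma \ref{second}, (\ref{lower}) and (\ref{split}) together give
$$\Big(1+\frac1s\Big)B-2s\leq\|S\|\,\|Q\|-\frac B2.$$
Substituting (\ref{S}) and (\ref{Q}) finishes the proof.
\end{pf}

We can now prove theorem \ref{hyperbolic}. For every $s>2$, the number $B$ lies
between $\lambda_1^*$ and $s^2$. Let $s$ decrease to $2$ along a sequence for
which $B$ converges. The limit $B_0$ is at least $\lambda_1^*$ and satisfies
$$2B_0-4\leq\Big(\frac{B_0}{2}+2\Big)^{1/2}\Big(\frac83-\frac{B_0}{6}\Big)^{1/2}.$$
If $B_0\geq2$, squaring gives $49B_0^2-204B_0+128\leq0$. This polynomial takes
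the value $21/25$ at $17/5$, and increases from there on. So $B_0<17/5$ in all
cases.

Corollary \ref{lspace} follows as well. Its hypotheses imply that $b_1(M)=0$
and $\lambda_1^*>2$, so items 3 and 1 of the introduction apply. If
$\mathrm{Ric}\geq-2g$, then $h\leq2$ by Bishop's inequality. Theorem \ref{main}
in the first case, and theorem \ref{hyperbolic} in the second, exclude
non-trivial actions on the line.

\section{An extremal example}\label{example}

Let $\Lambda\subset PSL(2,\mathbb{R})$ be the $(2,3,7)$ triangle group. The
manifold $M=\Lambda\backslash PSL(2,\mathbb{R})$ is the unit tangent bundle of
the orbifold $\Lambda\backslash\mathbb{H}^2$, and is the homology sphere
$\Sigma(2,3,7)$. Its fundamental group is a lattice in the universal cover of
$PSL(2,\mathbb{R})$, so it acts non-trivially on the universal cover of
$\mathbb{R}P^1$.

Give $M$ the metric and orientation for which the canonical forms $e^1,e^2$ and
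the connection form $e^3$ are a positive orthonormal coframe. They satisfy
$$de^1=e^3\wedge e^2,\qquad de^2=e^1\wedge e^3,\qquad de^3=e^1\wedge e^2.$$
Let $X_1,X_2,V$ be the dual frame. Then $[X_1,X_2]=-V$, and $V$ is a Killing
field whose flow has period $2\pi$. We write $\Delta=d^*d$ on functions.

\begin{lem}\label{scalar}
Every non-zero eigenvalue of $\Delta$ on $M$ is at least $2$.
\end{lem}
\begin{pf}
Since $V$ commutes with $\Delta=-X_1^2-X_2^2-V^2$, it is enough to consider
complex eigenfunctions $\varphi$ with $V\varphi=im\varphi$ for an integer $m$.
Expanding the two inequalities $\|(X_1\pm iX_2)\varphi\|^2\geq0$ gives
$\|X_1\varphi\|^2+\|X_2\varphi\|^2\geq|m|\,\|\varphi\|^2$. So for $m\neq0$ the
eigenvalue is at least $|m|+m^2\geq2$.

If $m=0$, then $\varphi$ is an eigenfunction on the orbifold, which is the
double of a triangle $D$ with angles $\pi/2$, $\pi/3$, $\pi/7$. Its even and
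odd parts under the reflection solve the Neumann and Dirichlet problems on $D$.
Draw $D$ in the Klein model, with the right angle at the origin. The longer leg
has hyperbolic length $l$ with $\cosh l=1/(2\sin(\pi/7))$, and Euclidean length
$\tanh l<1/2$. So $D$ is a Euclidean triangle inside the disc of radius $1/2$,
where the hyperbolic metric lies between the Euclidean metric and twice the
Euclidean metric. By the minimax principle, the hyperbolic eigenvalues of $D$
are at least one quarter of the Euclidean ones. A convex plane domain of
diameter at most $1$ has first non-zero Neumann eigenvalue at least $\pi^2$
\cite{pw}. The same bound holds for its first Dirichlet eigenvalue, since it
lies in a strip of width $1$. Finally, $\pi^2/4>2$.
\end{pf}

\begin{propo}\label{sharp}
For this metric, $\lambda_1^*=h^2=1$.
\end{propo}
\begin{pf}
We first show that $h\leq1$. Use upper half plane coordinates $(x,y)$ on
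$\mathbb{H}^2$ and a real coordinate $\vartheta$ on the fibers of
$\Mt\rightarrow\mathbb{H}^2$, so that $e^3=\pm(d\vartheta+dx/y)$. Then
$|d\vartheta|=\sqrt2$, and the volume is the product of hyperbolic area and
$d\vartheta$. A ball of radius $R$ in $\Mt$ is thus contained in the product of
a hyperbolic disc of radius $R$ and an interval of length $2\sqrt2R$. Its
volume is $O(Re^R)$.

Next we show that $\lambda_1^*\geq1$. Let $a$ be a non-zero real coclosed form
with $*da=\mu a$. We have $\mu\neq0$ because $b_1(M)=0$, and we must show that
$|\mu|\geq1$. Put $\varphi=a(V)$. Cartan's formula for the Lie derivative reads
\begin{equation}\label{cartan}
L_Va=d\varphi+\mu\,{*}(a\wedge e^3).
\end{equation}
The left side is coclosed, since $V$ is a Killing field. Applying $d^*$ and
using $*de^3=e^3$, we obtain
$$\Delta\varphi=\mu\,{*}d(a\wedge e^3)=\mu(\mu-1)\varphi.$$
If $\varphi\neq0$, lemma \ref{scalar} shows that $\mu(\mu-1)$ is $0$ or at
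least $2$. Then $\mu=1$, $\mu\geq2$ or $\mu\leq-1$. If $\varphi=0$, then
(\ref{cartan}) says that $L_Va=\mu Ja$, where $J$ is a rotation by a right angle
in the plane spanned by $e^1$ and $e^2$. As $J$ commutes with $L_V$, we get
$L_V^2a=-\mu^2a$. The flow of $V$ has period $2\pi$, so $\mu$ is an integer,
and again $|\mu|\geq1$.

The inequality of theorem \ref{main} now gives
$1\leq\lambda_1^*\leq h^2\leq1$.
\end{pf}

This completes the proof of theorem \ref{main}. In this example the form of
theorem \ref{form} can be written down with $s=h$: take $a=e^1+e^3$ and
$\beta=-e^2$. Since $*de^3=e^3$ and $*de^1=-e^1$, corollary \ref{curl} is sharp
here too.

\end{document}
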